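\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\title[Self-similar random Euler flows]{On self-similar random solutions to the Euler equations satisfying Kolmogorov's 1941 hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

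\begin{abstract}
We show that the symmetry hypotheses of Kolmogorov's 1941 theory can be met exactly by solutions of the unforced three-dimensional Euler equations. For every $\eps>0$ we construct a random weak solution on $\R\times\R^3$ that dissipates energy at the constant rate $\eps$, and whose law is locally homogeneous in space and time, isotropic and self-similar with exponent $1/3$. Its structure functions of every order $m<3$ are finite and equal $C_m(\eps\ell)^{m/3}$ at all distances $\ell$. In particular, the two-thirds law holds exactly. The four-fifths law holds for space-time averages. The proof combines a convex integration scheme with piecewise constant velocities and a blow-up around a random point.
\end{abstract}
\maketitle

\section{Introduction}

This article deals with random weak solutions of the incompressible Euler equations on $\R\times\R^3$ that lose kinetic energy at a fixed rate $\eps>0$ per unit volume:
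\begin{equation}\label{euler}
\begin{gathered}
\Div u=0,\qquad \partial_t u+\Div(u\otimes u)+\nabla p=0,\\
\partial_t\frac{|u|^2}{2}+\Div\Big(\Big(\frac{|u|^2}{2}+p\Big)u\Big)=-\eps .
\end{gathered}
\end{equation}
Kolmogorov \cite{K41a} considered the small scales of a turbulent flow in the frame that moves with the fluid velocity at a base point. He postulated that their law depends neither on the base point nor on the velocity there, that it is isotropic, and that in the inertial range $\eps$ is its only parameter. By dimensional analysis, the last postulate makes the law self-similar with exponent $1/3$. We ask whether any random solution of \eqref{euler} has all these symmetries.

We write $z=(t,x)$ and understand \eqref{euler} in the sense of distributions, for pairs $\omega=(u,p)$ in the Polish space
\[
\X=L^3_{\rm loc}(\R^4;\R^3)\times\big(L^{3/2}_{\rm loc}(\R^4)/\R\big).
\]
For fixed $\eps$, the system is invariant under the maps
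\begin{align*}
(T_zu)(z')&=u(z+z'), & (B_Vu)(t,x)&=V+u(t,x-tV),\\
(R_Ou)(t,x)&=O^{T}u(t,Ox), & (D_\lambda u)(t,x)&=\lambda^{-1/3}u(\lambda^{2/3}t,\lambda x),
\end{align*}
where $z\in\R^4$, $V\in\R^3$, $O\in O(3)$ and $\lambda>0$. The pressure undergoes the same changes of variables, and $D_\lambda$ also multiplies it by $\lambda^{-2/3}$. At a Lebesgue point $z$ of $u$, the passage to Kolmogorov's frame is
\[
\theta_z\omega=B_{-u(z)}T_z\omega,\qquad
(\theta_zu)(t',x')=u\big(t+t',x+x'+t'u(z)\big)-u(z).
\]

\begin{definition}\label{def:hom}
A probability measure $\PP$ on $\X$ is \emph{locally homogeneous} if, $\PP$-a.s., the origin is a Lebesgue point of $u$ with $u(0)=0$, and the $\sigma$-finite measure
\[
\MM=\int_{\R^3}(B_V)_*\PP\dd V
\]
is invariant under $T_z$ for every $z\in\R^4$.
\end{definition}

Under $\MM$, the pair $(u(z),\theta_z\omega)$ then has distribution $\mathrm{d}V\otimes\PP$ for every $z$. So the flow in the moving frame has law $\PP$ whatever the base point and the base velocity, as Kolmogorov required. One cannot ask for a finite measure with this property, compare \cite{FBA05}. Indeed, $u(0,y)$ would have the same law as $u(0,0)$ and would differ from it by an independent summand, which must then vanish.

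\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a probability measure $\PP$ on $\X$ such that:
\begin{enumerate}
\item[(i)] $\PP$-almost every $(u,p)$ solves \eqref{euler} on $\R\times\R^3$;
\item[(ii)] $\PP$ is locally homogeneous;
\item[(iii)] $\PP$ is invariant under $R_O$ for all $O\in O(3)$ and under $D_\lambda$ for all $\lambda>0$;
\item[(iv)] each point $(0,x)$ is a.s.\ a Lebesgue point of $u$, and for every $0<m<3$ there is $C_m\in(0,\infty)$, independent of $\eps$, with
\[
\EE|u(0,x+y)-u(0,x)|^m=C_m(\eps|y|)^{m/3}\qquad\text{for all }x,y\in\R^3 .
\]
\end{enumerate}
\end{theorem}

Some remarks on the scope of the theorem are in order.
\begin{itemize}
\item The symmetries are exact, and no force acts on the fluid. The case $m=2$ of (iv) is the two-thirds law. The $-5/3$ spectrum and the four-fifths law are derived in Section~\ref{sec:cons}.
\item The difficulty lies in $\eps>0$. For $\eps=0$, a randomly rotated shear flow whose profile is a fractional Brownian motion of index $1/3$ satisfies (i)--(iii).
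\item We obtain no absolute moments of order $m\ge3$. Our building blocks contain vortex sheets, and we expect these moments to be infinite. Whether (i)--(iii) are compatible with finite moments of all orders is not decided here. We also do not claim that $\PP$ is unique, or that it arises from the Navier--Stokes equations in the inviscid limit.
\end{itemize}

\subsection{Literature on Kolmogorov's theory}
Accounts of the theory of \cite{K41a,K41c} can be found in \cite{Fri95,Dri26}. Frisch, Bec and Aurell \cite{FBA05} questioned whether local homogeneity is consistent with the nonlinear dynamics. Flandoli, Gubinelli, Hairer and Romito \cite{FGHR08} formalized the two-thirds law for the stochastic Navier--Stokes equations and gave conditions for its validity. The four-fifths law is known for stationary solutions of these equations under a weak anomalous dissipation hypothesis \cite{BCPW19}. Local versions for individual weak solutions of the Euler equations are due to Duchon and Robert \cite{DR00}, Eyink \cite{Eyi03} and Novack \cite{Nov24}. These results describe what a turbulent solution must satisfy if it exists. For a recent construction of self-similar random incompressible fields from a Gaussian noise acting at all scales, see \cite{AS26}. To our knowledge, no measure satisfying (i)--(iii) with $\eps>0$ has been constructed before.

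\subsection{Convex integration results}
De Lellis and Sz\'ekelyhidi \cite{DLS10} constructed bounded weak solutions obeying the local energy inequality. Isett \cite{Ise18} reached every H\"older exponent below $1/3$ without this inequality, using the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DS17}. Locally dissipative H\"older solutions were obtained in \cite{Ise22,DLK22}. Building on the intermittent schemes of \cite{BMNV23,NV23}, Giri, Kwon and Novack \cite{GKN23} produced locally dissipative solutions in $C_tB^\beta_{3,\infty}$ for each $\beta<1/3$. Statistically stationary solutions were constructed in \cite{HZZ22}. To produce a $D_\lambda$-invariant law from a single solution, one needs bounds at exactly the exponent $1/3$ that are strong enough to carry the energy balance to the limit. The super-exponentially growing frequencies of these schemes are not designed for this.

We use several known tools. These are Mikado flows \cite{DS17}, an unresolved energy current that is cancelled by third moments \cite{Ise22,DLK22}, and box splines \cite{BHR93}. Sobolev bounds for piecewise affine convex integration were obtained by tracking interfaces in \cite{RZZ18}. Letting the actual size of the residual set the amplitude, so that moment estimates close linearly, is a device used in stochastic convex integration \cite{BLW23}. Averaging over blow-ups is standard in fractal geometry \cite{MP98,Hoc10}, and our proof of local homogeneity is a Galilean version of Mecke's characterization of Palm measures \cite{Mec67}.

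\subsection{Structure of the paper}
Section~\ref{sec:not} introduces the relaxed system. In Section~\ref{sec:ci} we construct one deterministic solution with bounds that are uniform across scales. Section~\ref{sec:random} turns it into the measure $\PP$ and proves Theorem~\ref{thm:main}. Section~\ref{sec:cons} derives the classical laws. The appendix contains a localization lemma and the local four-fifths law.

\section{Notation and preliminaries}\label{sec:not}

The symbols $\lesssim$, $\eqsim$ and $O(\cdot)$ hide absolute constants, unless a subscript indicates a dependence. The mean of a periodic function is $\langle f\rangle$. A point $z$ is a Lebesgue point of $u$ with value $u(z)$ if the mean of $|u-u(z)|$ over small balls around $z$ tends to zero. This notion is preserved by invertible affine changes of variables. At all other points we set $u(z)=0$.

A \emph{state} is a tuple $S=(v,p,r,A,\kappa)$ with $v,\kappa\in\R^3$, $p,r\in\R$ and $A$ a symmetric trace-free matrix. We call $(r,A,\kappa)$ its \emph{residual}. The three entries represent unresolved energy, stress and energy current. Put $U(S)=(v,\Pi,e,q)$, where
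\[
\Pi=v\otimes v+pI+A,\qquad e=\tfrac12|v|^2+\tfrac32r,\qquad q=(e+p)v+Av+\kappa .
\]
The map $U$ is a bijection onto the set of tuples with symmetric $\Pi$. Its inverse is given by
\begin{equation}\label{inverse}
pI+A=\Pi-v\otimes v,\qquad r=\tfrac23e-\tfrac13|v|^2,\qquad \kappa=q-ev-\Pi v+|v|^2v .
\end{equation}
For fields of such tuples we define the linear operator
\[
\LL(v,\Pi,e,q)=(\Div v,\ \partial_tv+\Div\Pi,\ \partial_te+\Div q).
\]
Thus \eqref{euler} reads $\LL U(u,p,0,0,0)=(0,0,-\eps)$.

The equation $\LL U(S)=0$ is preserved when $S$ is replaced by either of
\begin{equation}\label{cov}
\begin{aligned}
&(av,a^2p,a^2r,a^2A,a^3\kappa)(t/\tau,x/\ell),&& a=\ell/\tau,\\
&(v+V,p+\pi,r,A,\kappa)(t,x-tV),&& V\in\R^3,\ \pi\in\R .
\end{aligned}
\end{equation}
For the second map, note that the new momentum flux is $\Pi+v\otimes V+V\otimes v$ plus a constant, the new energy is $\tilde e=e+V\cdot v+|V|^2/2$, and the new energy flux is $\tilde eV+q+\Pi V+(|V|^2/2+\pi)v+\pi V$.

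An \emph{$h$-grid} is a union of at most $200$ families of parallel equidistant hyperplanes in $\R^4$, with spacings in $[h/5,h]$, one of which is $\{t\in h\Z\}$. A field is \emph{constant off} a grid if it is constant on each component of the complement.

\section{Convex integration}\label{sec:ci}

We take $\eps=3/2$ and look for fields $S_n$ with
\[
\LL U(S_n)=(0,0,-\tfrac32)
\]
whose residuals tend to zero. The velocity of $S_n$ will be constant on each of countably many space-time cells. By \eqref{cov}, every cell can therefore be treated as if the fluid in it were at rest, with parameters chosen for that cell alone. The argument has three parts:
\begin{enumerate}
\item a perturbation that removes most of a constant residual from the unit cube;
\item a choice of parameters under which this step can be repeated;
\item a moment bound that is uniform across scales.
\end{enumerate}

\subsection{Building blocks}\label{sec:blocks}
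Let $\xi_1,\dots,\xi_6$ be the vectors $(3e_j\pm4e_k)/5$ with $(j,k)=(1,2),(2,3),(3,1)$, and let $\xi_{6+j}=e_j$ for $j=1,2,3$. The matrices $\xi_i\otimes\xi_i$, $i\le6$, form a basis of the symmetric matrices and add up to $2I$. Fix $\delta\in(0,1)$ such that every symmetric matrix within distance $3\delta$ of $I$ has all its coefficients in $[1/4,1]$.

Complete each $\xi_i$ to an orthonormal basis $(\xi_i,\xi_i',\xi_i'')$ of vectors in $\frac15\Z^3$. The families of lines
\[
\Gamma_i=\{x:\ \xi_i'\cdot(x-x_i)\in\Z,\ \xi_i''\cdot(x-x_i)\in\Z\}
\]
project to finitely many closed curves in $\R^3/5\Z^3$. We fix generic shifts $x_i$, so that the $\Gamma_i$ are at positive distance from each other.

Given a large integer $N$, let $f_i$ be the $N\Z^2$-periodic function that takes the values
\[
\frac{N}{\sqrt2}(1,-1,0)\quad(i\le6),\qquad \frac{N}{\sqrt6}(2,-1,-1)\quad(i\ge7)
\]
on the three unit squares of $[0,3]\times[0,1]$, and vanishes on the rest of $[0,N]^2$. Given $h>0$, put
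\[
\psi_i(x)=f_i\big(\xi_i'\cdot(x/h-Nx_i),\ \xi_i''\cdot(x/h-Nx_i)\big).
\]
This function is supported within distance $4h$ of $Nh\Gamma_i$. So the nine supports are disjoint when $N$ is large. Moreover,
\begin{equation}\label{means}
\langle\psi_i\rangle=0,\qquad\langle\psi_i^2\rangle=1,\qquad
\langle\psi_i^3\rangle=\begin{cases}0,&i\le6,\\ N/\sqrt6,&i\ge7.\end{cases}
\end{equation}

\subsection{The residual after one step}
Let $\Omega=(0,1)^4$. For $K\ge4$ define
\[
s(z)=\big(K\dist(z,\Omega^c)-1\big)_+,\qquad
\varrho(s)=\begin{cases}1-s^2/2,&s\le1,\\ 1/(2s^2),&s\ge1.\end{cases}
\]
Then $1+s\le K$ and $\varrho(s)\eqsim(1+s)^{-2}$.

\begin{proposition}\label{prop:step}
There are absolute constants $\Lambda_0$ and $C$ with the following property. Let $\Lambda\ge\Lambda_0$, $K\ge4$ and $h=\Lambda^{-10}K^{-1}$. Let $S=(0,0,r,A,\kappa)$ be a constant state with
\[
1\le r\le2,\qquad|A|\le\delta r,\qquad|\kappa|\le\Lambda r^{3/2}.
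\]
Then there is a field $\tilde S=(\tilde v,\tilde p,\tilde r,\tilde A,\tilde\kappa)$ on $\R^4$ that is constant off an $h$-grid, equals $S$ outside a compact subset of $\Omega$, and solves $\LL U(\tilde S)=0$. With $\mathcal E=\Lambda^{-2}(1+s)^{-3}$, it satisfies almost everywhere
\begin{subequations}
\begin{gather}
|\tilde v|\le C\Lambda,\qquad|\tilde p|\le C,\label{step:v}\\
|\tilde r-\varrho(s)r|\le\mathcal E,\label{step:r}\\
|\tilde A|\le(1-s^2)_+|A|+\mathcal E,\qquad
|\tilde\kappa|\le C\Lambda\mathbf 1_{\{s<1\}}+\mathcal E.\label{step:A}
\end{gather}
\end{subequations}
\end{proposition}

\subsection{Proof of Proposition \ref{prop:step}}

\subsubsection{Amplitudes}
Put $N=\lceil C'\Lambda\rceil$, and define real numbers $\beta_7,\beta_8,\beta_9$ by $\beta_{6+j}^3=2\sqrt6\,\kappa_j/N$. We choose the absolute constant $C'$ so large that $\sum_i\beta_i^2\le\delta/2$.

For $s\ge1$, set $b_i(s)=\beta_i$ if $i\ge7$, and define $b_1(s),\dots,b_6(s)>0$ by
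\[
\sum_{i\le6}b_i(s)^2\,\xi_i\otimes\xi_i=(1-\varrho(s))rI+A-\sum_{i\ge7}\beta_i^2\,\xi_i\otimes\xi_i .
\]
This is possible, with $b_i\eqsim1$ for $i\le6$, because $1-\varrho(s)\ge1/2$ and by the choice of $\delta$. For $0\le s\le1$, set $b_i(s)=s\,b_i(1)$ for all $i$. The $b_i$ are bounded Lipschitz functions with $b_i(0)=0$ and $|b_i'(s)|\lesssim(1+s)^{-3}$. For all $s\ge0$,
\begin{equation}\label{cancel}
\begin{aligned}
\sum_{i\le 9} b_i^2\,\xi_i\otimes\xi_i&=(1-\varrho)rI+\min(s,1)^2A,\\
\tfrac12\sum_{i\le 9} b_i^3\langle\psi_i^3\rangle\xi_i&=\min(s,1)^3\kappa .
\end{aligned}
\end{equation}

\subsubsection{Ansatz}
Evaluate $b_i$ and $\varrho$ at $s=s(z)$. Put $w=\sum_ib_i\psi_i\xi_i$ and $A^\circ=(1-s^2)_+A$, and let
\[
S^\circ=\big(w,\ (\varrho-1)r,\ \varrho r,\ A^\circ,\ (1-s^3)_+\kappa-A^\circ w\big).
\]
Since $|w|\lesssim\Lambda$, this field satisfies \eqref{step:v}--\eqref{step:A} with $\mathcal E$ replaced by $0$. The supports of the $\psi_i$ are disjoint, so \eqref{cancel} shows that the four components of $U(S^\circ)-U(S)$ are
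\begin{gather*}
\sum_ib_i\psi_i\xi_i,\qquad
\sum_ib_i^2(\psi_i^2-1)\,\xi_i\otimes\xi_i,\qquad
\tfrac12\sum_ib_i^2(\psi_i^2-1),\\
\tfrac12\sum_ib_i^3\big(\psi_i^3-\langle\psi_i^3\rangle\big)\xi_i
+\big(\tfrac52\varrho-1\big)r\sum_ib_i\psi_i\xi_i .
\end{gather*}

\subsubsection{Localization error}
By \eqref{means}, each summand has the form $c\,f\,\mathbf E$ treated in Lemma~\ref{lem:loc}. Here $f$ has mean zero and $|f|\lesssim N^3$. The coefficient is $c=c(s(z))$, with $c(0)=0$ and $|c'(s)|\lesssim(1+s)^{-3}$. As $s$ is $K$-Lipschitz, the oscillation of $c$ on the ball $B(z,10h)$ is $O(\Lambda^{-10}(1+s(z))^{-3})$.

Replace each summand by the field that Lemma~\ref{lem:loc} provides, add $U(S)$, and call the result $U(\tilde S)$. It is annihilated by $\LL$ and is constant off an $h$-grid. It equals $U(S)$ wherever $\dist(z,\Omega^c)<1/(2K)$. Furthermore,
\[
|U(\tilde S)-U(S^\circ)|\lesssim N^5\Lambda^{-10}(1+s)^{-3}\lesssim\Lambda^{-5}(1+s)^{-3}.
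\]
On the convex set where $|v|\lesssim\Lambda$ and $|\Pi|+|e|\lesssim\Lambda^2$, the map \eqref{inverse} has Lipschitz constant $O(\Lambda^2)$. Hence $|\tilde S-S^\circ|\lesssim\Lambda^{-3}(1+s)^{-3}$. This is at most $\mathcal E$ once $\Lambda_0$ is large.\qed

\subsection{An explicit choice of parameters}
For large $Z$, let
\[
\Lambda(Z)=\exp\big((\log Z)^{1/3}\big),\qquad K(Z)=\exp\big((\log Z)^{3/4}\big).
\]
Both functions increase to infinity. For every $k>0$, as $Z\to\infty$,
\begin{equation}\label{growth}
\frac{\Lambda(Z)^k}{K(Z)}\to0,\qquad\frac{K(Z)^k}{Z}\to0,\qquad
\frac{\Lambda(K(Z)Z)}{\Lambda(Z)}\to\infty .
\end{equation}
The last limit holds because $(L+L^{3/4})^{1/3}-L^{1/3}\sim L^{1/12}/3$. A large constant $Z_*$ will be fixed in Lemma~\ref{lem:children}.

\subsubsection{Cells}
A \emph{cell} consists of a constant state $(v,p,r,A,\kappa)$ and a set
\[
Q=\{(t,x):\ T-\tau<t<T,\ \ x-x_Q-tv\in(0,\ell)^3\}.
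\]
We put
\[
a=\ell/\tau,\qquad Z=a^2/\tau=a^3/\ell,\qquad\Lambda=\Lambda(Z),\qquad K=K(Z),
\]
and again $h=\Lambda^{-10}K^{-1}$. Kolmogorov scaling corresponds to $Z$ staying bounded. The \emph{normalized coordinates} $\big((t-T+\tau)/\tau,\ (x-x_Q-tv)/\ell\big)$ identify $Q$ with $\Omega$, and we use them to regard $s$ as a function on $Q$. The cell is \emph{admissible} if
\begin{equation}\label{adm}
Z\ge Z_*,\qquad a^2\le r\le2a^2,\qquad|A|\le(\delta-\Lambda^{-1})r,\qquad|\kappa|\le\Lambda r^{3/2}.
\end{equation}
We say that the cell \emph{carries} the field
\[
(v,\ p,\ r+T-t,\ A,\ \kappa)\qquad\text{on }Q.
\]
The term $T-t$ accounts for the energy that is still to be dissipated during the lifetime of the cell.

\subsubsection{Children}
Let $Q$ be admissible. Apply Proposition~\ref{prop:step} to the state $(0,0,r/a^2,A/a^2,\kappa/a^3)$, and transfer the result to $Q$ by \eqref{cov} and a translation. We keep the notation $\tilde S$ for the transferred field. Outside a compact subset of $Q$, it equals the state of $Q$.

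The grid cuts $Q$ into finitely many open convex polytopes $P$. On each of them $\tilde S$ is constant, and $\tilde r>0$ by \eqref{step:r}. Given $P$, put $a'=\tilde r^{1/2}$ and consider the images of the open dyadic cubes of $\R^4$ under the map
\[
(t,y)\mapsto(t,\ t\tilde v+a'y).
\]
Among those images that lie in $P$ and have duration $\tau'\le a'^2/Z_*$, select the maximal ones. They are disjoint and cover $P$ up to a null set. To such a set $Q'$, with final time $T'$, we assign the state
\[
(v',p',r',A',\kappa')=(\tilde v,\ \tilde p,\ \tilde r+T-T',\ \tilde A,\ \tilde\kappa).
\]
The resulting cells are the \emph{children} of $Q$. Their parameters are marked with a prime.

Together, the children carry the field $(\tilde v,\tilde p,\tilde r+T-t,\tilde A,\tilde\kappa)$ almost everywhere in $Q$. If $S$ is the state of $Q$, then passing from $Q$ to its children changes the image under $U$ of the carried field by
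\begin{equation}\label{change}
U(\tilde S)-U(S)+\big(0,0,0,\tfrac32(T-t)(\tilde v-v)\big).
\end{equation}
This field has compact support in $Q$. It is annihilated by $\LL$, since $\Div\tilde v=0$.

\begin{lemma}\label{lem:children}
If $Z_*$ is large enough, then every child $Q'$ of an admissible cell $Q$ is admissible. Moreover, for $z\in Q'$,
\begin{equation}\label{child}
a'\eqsim\frac{a}{1+s(z)},\qquad\ell'\le\frac\ell2,\qquad
r'\Big(1+\frac1{\Lambda'}\Big)\le r\Big(1+\frac1\Lambda\Big).
\end{equation}
\end{lemma}

\begin{proof}
The implicit constants in this proof do not depend on $Z_*$. We have $Z'\ge Z_*$ by construction. By \eqref{growth}, we may assume that
\[
0\le T-T'\le\tau=a^2/Z\le\Lambda^{-2}K^{-2}a^2 .
\]
With \eqref{step:r}, this shows that both $a'^2$ and $r'$ equal $\varrho(s)r\,(1+O(\Lambda^{-2}))$. Hence $a'^2\le r'\le2a'^2$, and the first claim in \eqref{child} holds. Since $\tau'\le h\tau$, we also get $\ell'\lesssim h\ell$, which gives the second claim. For the remaining assertions we distinguish two cases.

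\emph{Case $s(z)\ge1$.} By \eqref{step:A}, we have $|A'|\lesssim\Lambda^{-2}r'$ and $|\kappa'|\lesssim\Lambda^{-2}r'^{3/2}$. Also $r'\le2r/3$. As $\Lambda$ and $\Lambda'$ are at least $\Lambda(Z_*)$, both \eqref{adm} and \eqref{child} follow.

\emph{Case $s(z)<1$.} Now $a'^2\ge a^2/3$, so $Z'\ge Z/(3h)\ge KZ$. By \eqref{growth}, the ratio $\Lambda'/\Lambda$ exceeds any given absolute constant. Therefore \eqref{step:A} gives $|\kappa'|\le\Lambda'r'^{3/2}$. Since $1-s^2\le\varrho(s)$, it also gives
\[
|A'|\le\big(\delta-\Lambda^{-1}+O(\Lambda^{-2})\big)r'\le(\delta-1/\Lambda')\,r' .
\]
Finally, $r'\le(1+O(\Lambda^{-2}))r$ and $\Lambda'\ge2\Lambda$ imply the last claim in \eqref{child}.
\end{proof}

We now fix $Z_*$. The \emph{root} is the admissible cell $Q_*=(0,\ell_*)^4$, where $\ell_*=1/Z_*$, with the state $(0,0,1,0,0)$.

\subsection{Moment bounds}
Let $Q_0$ be an admissible cell and let $z$ be uniformly distributed in it. We write $\mathsf E$ for the expectation. Let $Q_n$ be the descendant of generation $n$ that contains $z$, with parameters $a_n,\ell_n,Z_n$ and so on. Given $Q_0,\dots,Q_n$, the point $z$ is uniform in $Q_n$. By \eqref{adm} and \eqref{child},
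\begin{equation}\label{apriori}
a_n\le2a_0,\qquad\ell_{n+1}\le\ell_n/2 .
\end{equation}
The next lemma is the central estimate. Near the boundary of a cell, $Z$ is multiplied by about $K$, but this happens only on a fraction of about $1/K$ of the volume.

\begin{lemma}\label{lem:moment}
Let $1/2\le\alpha<1$ and $\gamma=(1-\alpha)/5$. For every admissible cell $Q_0$,
\begin{equation}\label{drift}
\mathsf E\big[Z_1^\alpha(\ell_0/\ell_1)^\gamma\big]\le\tfrac12Z_0^\alpha+O_\alpha(1).
\end{equation}
If $Q_0=Q_*$, $0<\rho\le\ell_*$ and $\nu=\min\{n:\ell_n\le\rho\}$, then
\begin{equation}\label{renewal}
\mathsf E\sum_{n\le\nu}Z_n^\alpha\ell_n^{-\gamma}\lesssim_\alpha\rho^{-\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda,K,h,s$ refer to $Q_0$, and put $\beta=\alpha+\gamma\in(1/2,1)$. Since $\ell=a^3/Z$ and $a_0/a_1\lesssim K$,
\begin{equation}\label{pointwise}
Z_1^\alpha(\ell_0/\ell_1)^\gamma\lesssim K^{3\gamma}Z_0^{-\gamma}Z_1^\beta .
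\end{equation}
On the event $Z_1<2Z_*$, the right side is bounded, by \eqref{growth}.

Suppose that $Z_1\ge2Z_*$. By maximality, the dyadic cell of twice the size that contains $Q_1$ is not contained in the polytope $P$. By \eqref{step:v}, its diameter in the normalized coordinates of $Q_0$ is $O(\Lambda\tau_1/\tau_0)$. Let $d(z)$ be the normalized distance from $z$ to the union of the grid and $\partial\Omega$. Then $\tau_0/\tau_1\lesssim\Lambda/d(z)$, and so
\[
\frac{Z_1}{Z_0}=\frac{a_1^2}{a_0^2}\,\frac{\tau_0}{\tau_1}
\lesssim\frac{\Lambda}{(1+s(z))^2\,d(z)} .
\]
Divide $\Omega$ into cubes of side comparable to $h$. On each of them, $1+s$ is constant up to a bounded factor, and the mean of $d^{-\beta}$ is $O_\alpha(h^{-\beta})$ because $\beta<1$. Since $2\beta>1$, we obtain
\[
\int_\Omega(1+s)^{-2\beta}d^{-\beta}\dd z
\lesssim_\alpha h^{-\beta}\int_\Omega(1+s)^{-2\beta}\dd z
\lesssim_\alpha h^{-\beta}K^{-1}.
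\]
As $3\gamma+\beta-1=-\gamma$, the expectation of \eqref{pointwise} is therefore
\[
O_\alpha\big(1+\Lambda^{11}K^{-\gamma}Z_0^\alpha\big).
\]
By \eqref{growth}, $\Lambda^{11}K^{-\gamma}\to0$ as $Z_0\to\infty$. This proves \eqref{drift}.

Let $X$ be the left side of \eqref{renewal}. The stopping time $\nu$ is bounded by \eqref{apriori}, so $X$ is finite by \eqref{drift}. Applying \eqref{drift} to $Q_n$ on the event $n<\nu$ gives
\[
X\le Z_*^\alpha\ell_*^{-\gamma}+\tfrac12X+O_\alpha(1)\,\mathsf E\sum_{n<\nu}\ell_n^{-\gamma}.
\]
By \eqref{apriori}, the last sum is $O_\alpha(\rho^{-\gamma})$.
\end{proof}

\subsection{Convergence}
Let $S_n$ be the field carried by the descendants of $Q_0$ of generation $n$, and let $v_n,p_n$ be its velocity and pressure.

\begin{theorem}\label{thm:conv}
For every admissible cell $Q_0$, the pairs $(v_n,p_n)$ converge in $L^m(Q_0)$, for all $m<\infty$, to a solution $(u,p)$ of \eqref{euler} in $Q_0$ with $\eps=3/2$. If $Z_0\le M$ and $m\ge1$, then
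\begin{equation}\label{tail}
\mathsf E\Big|\frac{u-v_n}{a_0}\Big|^m+\mathsf E\Big|\frac{p-p_n}{a_0^2}\Big|^m
\lesssim_{m,M}2^{-n/3}.
\end{equation}
\end{theorem}

\begin{proof}
Iterating \eqref{drift} gives $\sup_n\mathsf EZ_n^{1/2}\lesssim_M1$. By \eqref{apriori} and $a^3=Z\ell$, we have $a_n/a_0\le\min\{2,\ Z_n^{1/3}2^{-n/3}\}$. Hence, for every $m\ge1$,
\[
\mathsf E(\Lambda_na_n/a_0)^m\lesssim_m2^{-n/3}\,\mathsf E\big[\Lambda_n^mZ_n^{1/3}\big]
\lesssim_{m,M}2^{-n/3}.
\]
By \eqref{step:v}, we have $|v_{n+1}-v_n|\lesssim\Lambda_na_n$ and $|p_{n+1}-p_n|\lesssim a_n^2$. This proves the convergence and \eqref{tail}.

By \eqref{adm} and $\tau_n\le a_n^2$, the three entries of the residual of $S_n$ are $O(a_n^2)$, $O(a_n^2)$ and $O(\Lambda_na_n^3)$. They tend to zero in every $L^m$. Thus $U(S_n)\to U(u,p,0,0,0)$ in $L^1$.

We have $\LL U(S_0)=(0,0,-3/2)$. The difference $U(S_{n+1})-U(S_n)$ is integrable and is a sum of disjointly supported fields of the form \eqref{change}. So it is annihilated by $\LL$, and the equation passes to the limit.
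\end{proof}

Let $\omega_*=(u_*,p_*)$ be the solution that belongs to the root, extended $\ell_*\Z^4$-periodically. The extension is only a convenience, and we use the equations only inside $Q_*$.

\begin{corollary}[Regularity]\label{cor:reg}
For $1\le m<3$ and $y\in\R^3$,
\[
\|u_*(\cdot+(0,y))-u_*\|_{L^m(Q_*)}\lesssim_m|y|^{1/3}.
\]
\end{corollary}

\begin{proof}
We have $u_*=\sum_Qw_Q$ on $Q_*$, where $Q$ runs over the root and all its descendants, and $w_Q=\tilde v-v$ is the perturbation added in $Q$. The series converges absolutely in $L^1$, by the preceding proof.

Choose $\alpha\in[1/2,1)$ with $\alpha>m/3$. The function $w_Q$ is supported in $Q$, is $O(\Lambda a)$, and is constant off an $h$-grid in normalized coordinates. Using $a^3=Z\ell$ and \eqref{growth}, we find
\begin{align*}
\int_{\R^4}|w_Q(\cdot+(0,y))-w_Q|^m
&\lesssim|Q|(\Lambda a)^m\min\Big\{1,\frac{|y|}{h\ell}\Big\}\\
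&\lesssim_m|Q|Z^\alpha\ell^{m/3}\min\Big\{1,\frac{|y|}{\ell}\Big\}.
\end{align*}
Let $\mathcal Q_j$ be the family of cells with $2^{-j-1}<\ell\le2^{-j}$. These cells are disjoint by \eqref{apriori}. By \eqref{renewal} with $\rho=2^{-j-1}$, we have $\sum_{\mathcal Q_j}|Q|Z^\alpha\lesssim_m1$. At each point, at most two of the cells or their periodic copies contribute to the increment of $\sum_{\mathcal Q_j}w_Q$. Hence the norm in question is at most a constant times
\[
\sum_j2^{-j/3}\min\big\{1,(2^j|y|)^{1/m}\big\}\lesssim_m|y|^{1/3}.
\]
The last step uses $m<3$.
\end{proof}

\begin{corollary}[Compactness]\label{cor:compact}
Fix $M$. Consider the pairs $\big((u-v_0)/a_0,\ (p-p_0)/a_0^2\big)$ that belong to admissible cells with $Z_0\le M$, written in normalized coordinates. They form a relatively compact subset of $L^3(\Omega)$.
\end{corollary}

\begin{proof}
By \eqref{tail}, it suffices to prove this for $(v_n,p_n)$ with $n$ fixed. After normalization, these functions are bounded in $L^4(\Omega)$ and constant on each cell $Q_n$. By \eqref{apriori} and \eqref{drift} with $\alpha=1/2$,
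\[
|Q_n|/|Q_0|\ge\tfrac12(\ell_n/\ell_0)^4,\qquad\mathsf E(\ell_0/\ell_n)^{1/10}\lesssim_{n,M}1 .
\]
So a bounded number of cells covers all of $\Omega$ except for a set of prescribed small measure. Up to a uniformly small error in $L^3$, our functions are therefore sums of a bounded number of bounded multiples of indicators of convex sets. Such sums are bounded in $BV\cap L^\infty$, and hence relatively compact in $L^3(\Omega)$.
\end{proof}

\section{The random solution}\label{sec:random}

Let $z_0$ be uniform in $Q_*$, let $O$ be Haar distributed in $O(3)$, and let $\log\lambda$ be uniform in $[-2k,-k]$, all three independent. For $k\ge1$, we denote by $\PP_k$ the law on $\X$ of
\[
R_OD_\lambda\theta_{z_0}\omega_*,
\]
and by $\EE_k$ its expectation.

\subsection{Tightness}
Put $W_L=\{|t|<L,\ |x|<L\}$.

\begin{lemma}\label{lem:tight}
For all $L,\sigma>0$ there is a compact subset $\mathcal K$ of $L^3(W_L)\times(L^{3/2}(W_L)/\R)$ with the following property. For every sufficiently small fixed $\lambda$, with probability at least $1-\sigma$, the restriction of $D_\lambda\theta_{z_0}\omega_*$ to $W_L$ lies in $\mathcal K$ and solves \eqref{euler}.
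\end{lemma}

\begin{proof}
We choose constants $M_1,M_2,M_3$ in this order. Put $\rho=M_3\lambda$, which is less than $\ell_*$ for small $\lambda$. Let $Q$ be the first cell around $z_0$ with $\ell\le\rho$. By \eqref{renewal} and Markov's inequality, there is $M_1=M_1(\sigma)$ such that, with probability at least $1-\sigma/2$,
\[
Z_*\le Z\le M_1,\qquad\rho/M_1\le\ell\le\rho .
\]
Given such a cell $Q$, the point $z_0$ is uniform in it. By \eqref{tail} with $n=0$, there is $M_2=M_2(\sigma)$ such that the following holds with conditional probability at least $1-\sigma/2$. The normalized distance from $z_0$ to $\partial Q$ is at least $1/M_2$, and the vector $V=(u_*(z_0)-v)/a$ satisfies $|V|\le M_2$.

The field $D_\lambda\theta_{z_0}\omega_*$ at $(t,x)$ involves the value of $\omega_*$ at a point whose normalized coordinates differ from those of $z_0$ by
\[
\big(\mu t,\ (\lambda/\ell)x+\mu tV\big),\qquad\text{where }\ \mu=\lambda^{2/3}/\tau=Z^{1/3}(\lambda/\ell)^{2/3}.
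\]
We have $1/M_3\le\lambda/\ell\le M_1/M_3$. For large $M_3$, all such points with $(t,x)\in W_L$ lie in $Q$. So the equations hold on $W_L$.

The affine maps $W_L\to\Omega$ just described range in a compact set of invertible maps. The vector $V$ and the amplitude factor $a\lambda^{-1/3}=(Z\ell/\lambda)^{1/3}$ are bounded. The existence of $\mathcal K$ now follows from Corollary~\ref{cor:compact}.
\end{proof}

The group $O(3)$ is compact and preserves $W_L$, and each single measure $\PP_k$ is tight. So the lemma shows that the sequence $(\PP_k)$ is tight on $\X$. We fix a weak limit $\PP$ along a subsequence.

\subsection{Local homogeneity}
In Kolmogorov's frame at $z=(t,x)$, the old origin has the coordinates
\[
\iota(\omega,z)=\big(-t,\ tu(z)-x\big).
\]
Define $J(\omega,z)=(\theta_z\omega,\iota(\omega,z))$.

\begin{lemma}\label{lem:J}
The measures $\PP_k\otimes\mathrm dz$ and $\PP\otimes\mathrm dz$ are invariant under $J$.
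\end{lemma}

\begin{proof}
The measure $\PP_k$ is a mixture of laws of $\theta_{z_0}\bar\omega$, where $\bar\omega=R_OD_\lambda\omega_*$ is periodic and $z_0$ is uniform modulo its lattice. For such a law, put
\[
z_1=z_0+\big(t,\ x+t\bar u(z_0)\big).
\]
The map $z\mapsto z_1$ preserves Lebesgue measure. At Lebesgue points we have $\theta_z\theta_{z_0}\bar\omega=\theta_{z_1}\bar\omega$, and $J$ corresponds to exchanging $z_0$ and $z_1$. This exchange preserves Lebesgue measure on $\R^4\times\R^4$ modulo the diagonal action of the lattice. Hence $J$ preserves $\PP_k\otimes\mathrm dz$ and is almost everywhere an involution.

Let $F,G\ge0$ be bounded continuous functions on $\X\times\R^4$ that vanish for $z$ outside a compact set. By the first part,
\begin{equation}\label{sym}
\EE_k\int F\cdot(G\circ J)\dd z=\EE_k\int G\cdot(F\circ J)\dd z .
\end{equation}
Both inner integrals are bounded continuous functions of $\omega$. Indeed, if $\omega_j\to\omega$, then $u_j(z)\to u(z)$ for almost every $z$ along a subsequence, and $B_VT_z\omega$ is jointly continuous in $(V,\omega)$. So \eqref{sym} also holds for $\PP$. Letting $G\uparrow1$ finishes the proof.
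\end{proof}

\begin{proposition}\label{prop:hom}
The measure $\PP$ is locally homogeneous.
\end{proposition}

\begin{proof}
For every $\omega$ and almost every $z$, the origin is a Lebesgue point of $\theta_zu$ with value $0$. By Lemma~\ref{lem:J}, the same is true of $u$ itself, $\PP$-almost surely.

Let $F\ge0$ be measurable on $\X$, and let $\varphi\ge0$ have integral $1$ on $\R^4$. For $z=(t,x)$ and $V\in\R^3$, put $\zeta=(t,x-tV)$ and $V'=V+u(\zeta)$. Then
\[
T_zB_V\omega=B_VT_\zeta\omega=B_{V'}\theta_\zeta\omega .
\]
If $\iota(\omega,\zeta)=(t',x')$, then $z=(-t',-x'-t'V')$. We substitute first $\zeta$ for $z$ and then $V'$ for $V$. Lemma~\ref{lem:J} gives
\begin{align*}
\int\varphi(z)\,\MM(F\circ T_z)\dd z
&=\EE\iint\varphi(-t',-x'-t'V')\,F(B_{V'}\theta_\zeta\omega)\dd\zeta\dd V'\\
&=\EE\iint\varphi(-t,-x-tV')\,F(B_{V'}\omega)\dd z\dd V'=\MM(F).
\end{align*}
Apply this identity once to $(F\circ T_{z_1},\varphi)$ and once to $(F,\varphi(\cdot-z_1))$. The left sides agree, so $\MM(F\circ T_{z_1})=\MM(F)$ for every $z_1$.
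\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
First let $\eps=3/2$.

\textit{ad (i).} The set of $\omega$ that solve \eqref{euler} on $W_L$ is closed in $\X$. By Lemma~\ref{lem:tight}, its $\PP_k$-measure tends to $1$. Hence its $\PP$-measure is $1$, for every $L$.

\textit{ad (ii).} This is Proposition~\ref{prop:hom}.

\textit{ad (iii).} Each $\PP_k$ is invariant under $R_O$. The total variation distance between $\PP_k$ and $(D_\lambda)_*\PP_k$ is at most $2|\log\lambda|/k$. Both maps are continuous on $\X$, so they preserve $\PP$.

\textit{ad (iv).} By (ii), every fixed point is $\MM$-almost everywhere a Lebesgue point. For $z=(0,x)$, boosts do not move $z$, so the same holds $\PP$-a.s., and $\theta_zB_V\omega=\theta_z\omega$. Therefore $(u(z),\theta_z\omega)$ has distribution $\mathrm dV\otimes(\theta_z)_*\PP$ under $\MM$. It follows from (ii) that $(\theta_z)_*\PP=\PP$. Together with (iii), this gives
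\[
\EE|u(0,x+y)-u(0,x)|^m=|y|^{m/3}\,\EE|u(0,e_1)|^m .
\]

We show that the last moment is finite, and may assume $1\le m<3$. By Corollary~\ref{cor:reg},
\[
\sup_k\EE_k|u(0,e_1)|^m\lesssim_m1 .
\]
Let $\Phi=\min\{|\cdot|^m,M\}$, and let $\varphi,g\in C_c(\R^4)$ be nonnegative with $\int\varphi=1$ and $g\le1$. The functional
\[
\mathcal I(\omega)=\int g(z)\,\Phi\big(u(z+(0,e_1))-u(z)\big)\,\varphi(\iota(\omega,z))\dd z
\]
is bounded and continuous on $\X$. Lemma~\ref{lem:J} gives $\EE_k\mathcal I\le\EE_k\Phi(u(0,e_1))\lesssim_m1$, and hence $\EE\mathcal I\lesssim_m1$. As $g\uparrow1$, the same lemma shows that $\EE\mathcal I\to\EE\Phi(u(0,e_1))$. Letting $M\to\infty$ proves that the moment is finite.

Suppose that the moment vanishes. By (ii) and Fubini's theorem, $\MM$-almost every $u$ is then a function of $t$ alone. But $\MM$-almost every $\omega$ solves \eqref{euler} with $\eps>0$, which contradicts Lemma~\ref{lem:45}.

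For general $\eps$, push $\PP$ forward under
\[
(u,p)\mapsto(cu,c^2p)(ct,x),\qquad c=(2\eps/3)^{1/3}.
\]
This map multiplies the dissipation by $c^3$ and the increments at time zero by $c$. It preserves (ii) and (iii).\qed

\section{Consequences}\label{sec:cons}

Throughout this section, $\PP$ is the measure of Theorem~\ref{thm:main}.

\subsection{The two-thirds law and the energy spectrum}
The energy spectrum $E$ of a field with stationary and isotropic increments is defined by
\[
\EE|u(0,x+y)-u(0,x)|^2=4\int_0^\infty\Big(1-\frac{\sin k|y|}{k|y|}\Big)E(k)\dd k .
\]

\begin{corollary}
There is $C\in(0,\infty)$ such that $E(k)=C\eps^{2/3}k^{-5/3}$ for all $k>0$.
\end{corollary}

\begin{proof}
The left side equals $C_2(\eps|y|)^{2/3}$. For $E(k)=k^{-5/3}$ the integral converges, and by scaling it is a positive multiple of $|y|^{2/3}$.
\end{proof}

\subsection{The four-fifths law}
Since we have no absolute third moment, we state this law for space-time averages. Put
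\[
\mathcal S_\ell[u](t,x)=\frac1{4\pi}\int_{\mathbb S^2}
\Big(\big(u(t,x+\ell n)-u(t,x)\big)\cdot n\Big)^3\dd n .
\]

\begin{corollary}
Let $\varphi\in C_c^\infty(\R^4)$ have integral $1$, and let $\varphi_L(t,x)=L^{-11/3}\varphi(L^{-2/3}t,L^{-1}x)$. For every fixed $\ell>0$,
\[
\int\varphi_L\,\mathcal S_\ell[u]\dd z\longrightarrow-\frac45\,\eps\ell
\qquad\text{in probability as }L\to\infty .
\]
\end{corollary}

\begin{proof}
The integral equals $L\int\varphi\,\mathcal S_{\ell/L}[D_Lu]\dd z$. By self-similarity, it has the same law as $L\int\varphi\,\mathcal S_{\ell/L}[u]\dd z$. By Lemma~\ref{lem:45}, the latter tends almost surely to $-4\eps\ell/5$.
\end{proof}

\appendix
\section{Auxiliary results}

\subsection{A piecewise constant localization}
A smooth cutoff would destroy the constancy of the velocity. We use a box spline instead. Let $(\xi,\xi',\xi'')$ be an orthonormal basis, let $\bar x\in\R^3$ and $h>0$. Let $y_0=t/h$, and let $y_1,y_2,y_3$ be the components of $(x-\bar x)/h$ in this basis.

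\begin{lemma}\label{lem:loc}
There are at most $22$ families of parallel equidistant hyperplanes, depending only on these coordinates and forming an $h$-grid, such that the following holds. Let $f$ be an $N\Z^2$-periodic function with mean zero that is constant on the unit lattice squares. Let $c\in C(\R^4)$, and let $\mathbf E$ be one of the tuples
\[
(\xi,0,0,0),\qquad(0,\xi\otimes\xi,0,0),\qquad(0,0,1,0),\qquad(0,0,0,\xi).
\]
Then there is a field $U^c$, constant off the grid, such that $\LL U^c=0$ and, almost everywhere,
\[
|U^c(z)-c(z)f(y_2,y_3)\mathbf E|\lesssim N^2\|f\|_\infty\sup_{|z'-z|\le10h}|c(z')-c(z)| .
\]
\end{lemma}

\begin{proof}
We work in the coordinates $y$. Write $f=(f-\bar f(y_3))+\bar f(y_3)$, where $\bar f$ is the mean in $y_2$. Exchanging $y_2$ and $y_3$ for the second term, we may assume that $f$ has mean zero in $y_2$. In this case $11$ families will suffice.

\emph{Potentials.} For the four choices of $\mathbf E$, define a second order operator $H\mapsto\mathcal PH$ by listing its nonzero components:
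\begin{align*}
&v_1=\partial_2^2H,\quad v_2=-\partial_1\partial_2H,\quad
\Pi_{12}=\Pi_{21}=-\partial_0\partial_2H,\quad\Pi_{22}=2\partial_0\partial_1H;\\
&\Pi_{11}=\partial_2^2H,\quad\Pi_{12}=\Pi_{21}=-\partial_1\partial_2H,\quad\Pi_{22}=\partial_1^2H;\\
&e=\partial_2^2H,\quad q_2=-\partial_0\partial_2H;\\
&q_1=\partial_2^2H,\quad q_2=-\partial_1\partial_2H .
\end{align*}
In each case $\LL\mathcal P=0$, and $\mathcal P$ contains no derivative in $y_3$. If $H$ depends only on $(y_2,y_3)$, then $\mathcal PH=(\partial_2^2H)\mathbf E$.

\emph{The spline.} In the space of $(y_0,y_1,y_2)$, consider the vectors
\[
d_1=(1,0,0),\quad d_2=(0,1,0),\quad d_3=(0,0,1),\quad d_4=(1,1,1),\quad d_5=(2,4,1).
\]
Any three of them are linearly independent. Let $G$ be the density of $\sum_i\vartheta_id_i$, where the $\vartheta_i$ are independent and uniform in $[0,1]$.

For $i\ne j$, the derivative $\partial_{d_i}\partial_{d_j}G$ is a linear combination of four integer translates of the indicator of the parallelepiped spanned by the other three vectors. Each $d_i$ lies in the span of the others, so these derivatives span all second derivatives. Hence $\nabla^2G$ is bounded, has compact support, and is constant off the ten families $\{(d_i\times d_j)\cdot(y_0,y_1,y_2)\in\Z\}$. Their spacings lie in $[1/5,1]$, and one of them is $\{y_0\in\Z\}$. We add the family $\{y_3\in\Z\}$.

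The integer translates of the square spanned by $d_1$ and $d_2$ tile the plane $y_2=0$. Therefore
\[
\sum_{k_0,k_1\in\Z}G(y_0-k_0,y_1-k_1,y_2)=G_0(y_2),
\]
where $G_0$ is the density of $\vartheta_3+\vartheta_4+\vartheta_5$. It satisfies $G_0''=\mathbf 1_{[0,1)}-2\cdot\mathbf 1_{[1,2)}+\mathbf 1_{[2,3)}$.

\emph{The field.} Let $f_{j,l}$ be the value of $f$ on $[j,j+1)\times[l,l+1)$. Summing twice in $j$ and subtracting means, we find a periodic array $F$ with
\[
F_{j,l}-2F_{j-1,l}+F_{j-2,l}=f_{j,l},\qquad|F|\lesssim N^2\|f\|_\infty .
\]
For $k\in\Z^4$, put
\[
H_k(y)=F_{k_2,k_3}\,G(y_0-k_0,y_1-k_1,y_2-k_2)\,\mathbf 1_{[k_3,k_3+1)}(y_3).
\]
Then $\sum_k\mathcal PH_k=f\mathbf E$. The field $U^c=\sum_kc(k)\mathcal PH_k$ is annihilated by $\LL$ and is constant off the grid. Finally,
\[
U^c(y)-c(y)f\mathbf E=\sum_k\big(c(k)-c(y)\big)\mathcal PH_k(y),
\]
and only indices with $|k-y|\le10$ contribute.
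\end{proof}

\subsection{The local four-fifths law}
The next lemma is the local law of \cite{DR00,Eyi03} in the form given in \cite{Nov24}. We include a proof because our solutions are only locally integrable.

\begin{lemma}\label{lem:45}
If $(u,p)\in\X$ solves \eqref{euler}, then $\ell^{-1}\mathcal S_\ell[u]\to-\frac45\eps$ in the sense of distributions as $\ell\to0$.
\end{lemma}

\begin{proof}
We sum over repeated indices. Let $\mathsf k_{ij}=\mathsf k_{ji}$ and $\mathsf k_0$ be smooth compactly supported kernels on $\R^3$ with $\partial_i\mathsf k_{ij}=\partial_j\mathsf k_0$. Write $u'=u(t,x+y)$, $p'=p(t,x+y)$ and $w=u'-u$, and put
\[
\bar u_i=\int\mathsf k_{ij}u_j'\dd y,\qquad\bar p=\int\mathsf k_0\,p'\dd y .
\]
Then $\Div\bar u=0$ and $\partial_t\bar u_i+\partial_l\int\mathsf k_{ij}u_j'u_l'\dd y+\partial_i\bar p=0$. Since $\bar u$ is smooth in $x$, we may multiply this equation by $u$ and the momentum equation by $\bar u$. Adding the results and using $\Div u=0$, we obtain
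\begin{multline*}
\partial_t(u\cdot\bar u)
+\Div\Big((u\cdot\bar u)u+p\bar u+\bar pu+\frac12\int\mathsf k_{ij}u_i'u_j'\,w\dd y\Big)\\
=-\frac12\int\partial_l\mathsf k_{ij}\,w_iw_jw_l\dd y .
\end{multline*}
After testing in $(t,x)$, all the integrands are continuous in $y$. By mollification, the identity therefore extends to compactly supported kernels of bounded variation.

Let $B$ be the unit ball, and take
\[
\mathsf k=\big((1-|y|^2)I+y\otimes y\big)\mathbf 1_B,\qquad\mathsf k_0=|y|^2\mathbf 1_B .
\]
These kernels satisfy $\partial_i\mathsf k_{ij}=\partial_j\mathsf k_0$, and their integrals are $\frac{4\pi}5I$ and $\frac{4\pi}5$. The expression $\partial_l\mathsf k_{ij}w_iw_jw_l$ vanishes inside $B$. On $\partial B$ it equals $-(w\cdot n)^3$ times the surface measure.

Now use the kernels $\ell^{-3}\mathsf k(\cdot/\ell)$ and $\ell^{-3}\mathsf k_0(\cdot/\ell)$. The right side of the identity becomes $2\pi\ell^{-1}\mathcal S_\ell[u]$. As $\ell\to0$, the left side tends to
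\[
\frac{4\pi}5\Big(\partial_t|u|^2+\Div\big((|u|^2+2p)u\big)\Big)=-\frac{8\pi}5\eps .\qedhere
\]
\end{proof}

\end{document}
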